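# Stationary fluctuations for boundary-driven non-gradient lattice gases via a Lipschitz estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spohn predicted in 1983 that a lattice gas carrying a steady current between two reservoirs has Gaussian density fluctuations with an explicit long-range covariance. We prove this in every dimension $d\ge2$ for speed-change exclusion processes with scalar diffusion matrix, at arbitrary reservoir densities in $(0,1)$. The rates need not be gradient, attractive or close to constant, and no formula for the stationary measure is used. We also show that these non-reversible processes mix in time $O(N^2\log N)$. Both results come from a Lipschitz estimate for the semigroup, which serves as a Boltzmann–Gibbs principle out of equilibrium.

## 1. Introduction

Hydrodynamic limits are known for many stochastic lattice gases. Their fluctuations are much less understood, as Spohn [S2] and Jensen–Yau [JY] stressed. Yang [Y] argues that a theory of fluctuations should rest on the local dynamics rather than on a global invariant measure, and names open boundaries as a test. The basic example is a system between two reservoirs of different densities. Its stationary measure is unknown, and Spohn [S1] predicted that it has Gaussian fluctuations with long-range correlations. This prediction is a cornerstone of macroscopic fluctuation theory [BDGJL]. We first recall related work.

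- The stationary law of large numbers was proved for gradient models by Eyink–Lebowitz–Spohn [ELS], and for a one-dimensional non-gradient model by Kipnis–Landim–Olla [KLO].
- Stationary fluctuations have been derived for simple exclusion [S1, LMO], for its weakly asymmetric version [DELO, DL], and for other models with special structure, such as [DC].
- Without reservoirs, non-equilibrium fluctuations were obtained by Chang–Yau [CY] in $d=1$, by Jara–Menezes [JM] for weak perturbations of simple exclusion in $d\le3$, and by Landim–Sethuraman [LS] for gradient exclusion processes in $d\le3$. The last two papers need relative entropy $o(N^{d/2})$ with respect to a product measure. Non-gradient models and $d\ge4$ are listed as open in [LS].

**We prove Spohn's prediction for non-gradient exclusion processes in every dimension $d\ge2$, arbitrarily far from equilibrium.** Relative entropy enters only through bounds of the form $N^{d-\gamma}$ with $\gamma$ small. The fluctuations are obtained from the response of the system to the displacement of one particle.

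### 1.1 The Model

Let $\mathbb S=\{1,\dots,N-1\}\times(\mathbb Z/N\mathbb Z)^{d-1}$ and $\eta\in\{0,1\}^{\mathbb S}$. The hyperplanes $x_1=0$ and $x_1=N$ are the *faces*. Let $\sigma_{xy}$ exchange $\eta_x$ and $\eta_y$, and put $\nabla_{xy}=\sigma_{xy}-1$. For a bond $b=(x,x+e_i)$ put $e_b=e_i$ and $\pi_b=\eta_x-\eta_{x+e_i}$.

- The spins on $b$ are exchanged at rate $c_b=\tau_xc_i$. Here $c_i$ is a local function with $1\le c_i\le\bar c$, independent of the two exchanged spins. Near the faces, where this formula is meaningless, $c_b$ is any function with the same range, bounds and independence.
- Fix $\rho_\pm\in(0,1)$. At rate one, each spin next to the left (right) face is replaced by an independent Bernoulli variable of mean $\rho_-$ ($\rho_+$).

Let $L$ be the generator, $P_t$ the semigroup and $\mu^N$ the stationary measure. Let $E_\varrho$ denote expectation under the Bernoulli measure of density $\varrho$, and put $\chi=\varrho(1-\varrho)$. With $b_i=(0,e_i)$, the diffusion matrix is defined by
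$$2\chi\,p\cdot D(\varrho)p=\inf_{\psi\text{ local}}\sum_iE_\varrho\Big[c_i\Big(p_i\pi_{b_i}+\sum_x\nabla_{b_i}\tau_x\psi\Big)^2\Big].\tag{1.1}$$
It is smooth on $[0,1]$ by Bernardin [B], and uniformly positive.

**Assumption 1.1.** $D(\varrho)$ is a multiple of the identity. This holds whenever the rates have the symmetries of the lattice.

### 1.2 The Theorem

Let $\Theta'=D$. The stationary profile $\rho$ on $[0,1]\times\mathbb T^{d-1}$ is given by $\Theta(\rho(v))=(1-v_1)\Theta(\rho_-)+v_1\Theta(\rho_+)$. Let $Q_r$ be the semigroup of $D(\rho)\Delta$ with Dirichlet conditions. For the stationary process and $f\in C_c^\infty((0,1)\times\mathbb T^{d-1})$, put
$$X^N_t(f)=N^{-d/2}\sum_xf(x/N)\big(\eta_x(N^2t)-E_{\mu^N}\eta_x\big).$$

**Theorem 1.2.** *Let $d\ge2$ and adopt Assumption 1.1. The finite-dimensional distributions and the covariances of $X^N$ converge to those of the centered Gaussian field with*
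$$\operatorname{Cov}(X_t(f),X_s(g))=\int_0^\infty\!\!\int2(\chi D)(\rho)\,\nabla Q_{r+t-s}f\cdot\nabla Q_rg\,dv\,dr,\qquad t\ge s.$$

Integrating by parts gives Spohn's formula, in which the second term is the long-range part:
$$\operatorname{Var}X_0(f)=\int\chi(\rho)f^2\,dv+\int_0^\infty\!\!\int\Delta\big[(\chi D)(\rho)\big]\,(Q_rf)^2\,dv\,dr.$$

**Theorem 1.3.** *Under the same assumptions there is a constant $C$ such that $\max_\eta\|P_t(\eta,\cdot)-\mu^N\|_{\rm TV}\to0$ for $t=CN^2\log N$.*

### 1.3 Additional Context

We do not treat $d=1$, anisotropic $D$, interacting Gibbs measures, or tightness in path space.

The proof borrows several ideas.

- The non-gradient method is Varadhan's [V], in the form of Funaki–Uchiyama–Yau [FUY]. Its quantitative version, due to Funaki–Gu–Wang [FGW] and Gu–Yang [GY], is an essential input.
- Averaging conditional expectations over boxes to get a Caccioppoli inequality comes from [JLQY, GGM].
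- Local, relative and two-scale entropy estimates follow [F, Yau, GOVW].
- The passage from homogenization to Lipschitz bounds follows [AL, AKM]. Commuting derivatives with the generator is in the spirit of [NS].
- The formula for $D'$ in Lemma A.3 is of the kind found in [B, GGMN].

### 1.4 Outline

Section 2 introduces the class of measures on which we work. Section 3 proves both theorems from four propositions and explains the strategy. Sections 4–7 prove these propositions. The appendix contains static estimates and the results we quote.

### 1.5 Conventions

- Time is microscopic, and macroscopic functions are evaluated at $x/N$. For a lattice function, $\nabla_b\varphi=\varphi(x+e_i)-\varphi(x)$. The measure $\nu$ is the product measure with profile $\rho$, and $\lambda=\log\frac\rho{1-\rho}$.
- We view a reservoir update as a swap along a *boundary bond* with a *ghost*, an independent Bernoulli$(\rho_\pm)$ spin that is then forgotten. Measures are always extended by independent ghosts. Thus $L=\sum_bc_b\nabla_b$, with $c_b=1$ on boundary bonds and ghosts averaged out.
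- Measures are functions of $\eta$, and $\|\cdot\|$ is the $\ell^2$ norm in $\eta$. The images of $q$ under one or two spin flips are $q^x$ and $q^{x,y}$. We put $\mathsf d_xu=u^{\eta_x=1}-u^{\eta_x=0}$ and $\mathsf K_x=\eta_x\mathsf d_x$. We write $\nabla_bu=\pi_b\,\partial_bu$, with $\partial_bu$ independent of the two spins of $b$.
- We put $\mathcal D_{xy}=\|\nabla_{xy}\sqrt q\|^2$ and $\mathcal E_{xy}=E_q(\nabla_{xy}u)^2$. A subscript $B$ denotes the sum over bonds meeting $B$, and $\mathcal D=\mathcal D_{\mathbb S}$. A function $g_b$ is *odd* if $\sigma_bg_b=-g_b$. In that case
$$E_qg_b=-\tfrac12\textstyle\sum_\eta g_b\nabla_bq,\qquad|E_qg_b|\le\mathcal D_b^{1/2}(E_qg_b^2)^{1/2}.\tag{1.2}$$
- Boxes have comparable sides. If $B$ does not touch a face, $\mathcal T_B$ permutes its spins uniformly and $\mathcal F_B$ is generated by the outside spins and the particle number in $B$. If $B$ touches a face, $\mathcal T_B$ resamples it with density $\rho_\pm$ and $\mathcal F_B$ is generated by the outside spins.
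- *Negligible* means $O(N^{-K})$ for every $K$, and *w.o.p.* means outside an event of negligible probability. We omit negligible terms from inequalities. The notation $X\prec Y$ means $X\le N^{o(1)}Y$. Statements hold for all sequences of parameters, hence uniformly in them.
- Each of the exponents $\gamma,\gamma_1,\gamma_2,\gamma_3,\kappa,\epsilon,\delta$ is small compared with the previous ones; $\gamma$ is fixed in Lemma 4.2. We set
$$\ell_*=N^{9/10},\quad\ell_0=N^{1-2\kappa},\quad\ell_1=N^{1-\kappa},\quad R=N^\epsilon,\quad\omega(\ell)^2=\ell^{-d}+N^{-\kappa},$$
$$r_1=RN^{-\delta},\quad r=RN^{-(d+2)\delta},\quad r_*=rN^{-(d+2)^2\delta},\quad\tau=R^2N^{-(d+2)\delta}.$$

## 2. Regular Measures

Let $p_t=e^{t\Delta}$ be the lattice heat semigroup killed at the faces, and let
$$\mathcal Z=N^{-d-2}\langle\eta-\rho,\;p_{\ell_*^2}(-\Delta)^{-1}(\eta-\rho)\rangle.$$

**Definition 2.1.** A probability measure $q$ belongs to $\mathcal M(\Lambda)$ if the following hold.

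1. $\mathcal Z\le\Lambda N^{-2\gamma}$ on the support of $q$.
2. For each box $B$ of side $\ell$, there is a probability measure $q'$ on the outside spins with $q\le\exp\{\Lambda\ell^d(\omega(\ell)^2+\ell/\ell_0)\}\;q'\otimes\nu|_B$.

We call $q$ *regular* if it is within negligible total variation distance of $\mathcal M(\Lambda)$ for some $\Lambda=N^{o(1)}$.

For $\ell\ge\ell_0$ and $\Lambda$ large, the second condition is automatic. A *local operation* is a spin flip, or an average of compositions of swaps (ghosts allowed) within a box of side at most $R^2$.

**Lemma 2.2.** *(a) $\mathcal M(\Lambda)$ is convex. A local operation, or conditioning on an event of probability at least $e^{-\Lambda}$, multiplies the constant in condition 2 by at most $C$. It increases the bound on $\mathcal Z$ by at most $1/N$.*

*(b) Let $q$ be regular, let $h$ be a fixed local function, and let $|a_x|\le\ell^{-d}$ be supported in a box of side $\ell$. Then $|\sum_xa_x(\tau_xh-E_\nu\tau_xh)|\prec\omega(\ell)$ w.o.p. On average over the sub-boxes of side $m\le\ell\wedge N^{1/2}$, the marginals of $q$ and $\nu$ differ by $\prec m^{d/2}\omega(\ell)$ in total variation.*

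*Proof.* On a box of side $R^2$, the measure $\nu$ is within a factor $2$ of a homogeneous Bernoulli measure. If $B$ meets the box of the operation, use condition 2 for a box containing both. This gives (a). For (b), subdivide to reduce to $\ell\le N^{1/2}$. Then use Hoeffding's inequality for the first claim, and superadditivity of entropy with Pinsker's inequality for the second. ∎

By (a), **a bound on $|E_qX|$ that holds for all regular $q$ also holds for $|X|$ w.o.p.** Indeed, one can condition on the event where it fails.

In Sections 4 and 5 we *smooth* measures, by flipping each spin independently with probability $N^{-C_0}$ for a large constant $C_0$. This preserves regularity and gives $q^x\le N^{C_0}q$. It changes polynomially bounded averages, and the forward equation, by an arbitrarily small power of $N$. We omit these errors too.

Let $U=\log\nu+\Psi_{\nabla\lambda}$, where $\Psi$ is the corrector of (A.6) with range $m=N^{\gamma_2}$. Let $\zeta_x=(\nu^x/\nu)^{1/2}$.

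**Proposition 2.3.** *Let $q_t=qP_t$ for $t\le N^3$.*

*(a) For every $q$, the measure $q_t$ is regular once $t\ge CN^2\log N$. If $q$ is regular, so is $q_t$. There is $\Lambda_0=N^{o(1)}$ with the following property. If $\Lambda_0\le\Lambda=N^{o(1)}$, $q\in\mathcal M(\Lambda)$ and $t\ge\ell_1^2/2$, then $q_t$ is* inner*: up to a negligible error, it stays in $\mathcal M(\Lambda)$ after boundedly many local operations and conditioning on an event of probability at least $e^{-\log^2N}$.*

*(b) If $q$ is regular and $R\le\ell\le N^{1-3\kappa}$, then $\int_I\mathcal D_B\prec\ell^d\omega(\ell)^2$ for all boxes $B$ of side $\ell$ and intervals $I$ of length $\ell^2$.*

*(c) If $q$ is regular and $\ell\ge N^{1-3\kappa}$, then on average over any such space-time box lying after time $N^{2-\gamma_1}$,*
$$\mathcal D_b\le CN^{-2},\qquad\|\nabla_b\sqrt q-\tfrac12\sqrt q\,\nabla_bU\|^2\le N^{-2-\gamma_3},\qquad\|\sqrt{q^x}-\zeta_x\sqrt q\|^2\le N^{-\gamma_3}.$$

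## 3. Proof of Theorems 1.2 and 1.3

Fix $K$, and put $T=KN^2\log N$ and $u_t=P_{T-t}F$. We use two kinds of terminal data.

- $F=\langle f,\eta\rangle$. We then set $\mathfrak F=1/N$ and $G_t=Q_{(T-t)/N^2}f$.
- $|F|\le1$. We then set $\mathfrak F=1$.

**Definition 3.1.** A number $A$, bounded below by a power of $N$, is *admissible* at time $t$ if
$$|u_t-\mathcal T_Bu_t|\le W:=R^{1+d/2}A\quad\text{w.o.p.}$$
under every regular measure, for every box of side at most $N^{o(1)}R$.

Put $Y_{xy}=\eta_x(1-\eta_y)\nabla_{xy}$, where $x$ or $y$ may be a ghost, and $Y_k=\sum k(x,y)Y_{xy}$. A *mark* $z$ is one of two things. It is either a smooth probability bump $\varphi_z$ of scale $r_*$, supported at distance at least $r_*$ from the faces, or a reservoir, in which case $\varphi_z$ is the unit mass at a ghost. The *dipole* is $Y_{zz'}=Y_{\varphi_z\otimes\varphi_{z'}}$, and its length is $\mathsf l=R\vee\operatorname{dist}(z,z')$. Set
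$$\mathsf Y(t,\Lambda)=\sup\big\{|E_qY_{zz'}u_t|/\mathsf l:\ q\in\mathcal M(\Lambda),\ \mathsf l\le\Lambda R\big\}.$$

In the next three statements, $I$ is an interval starting at $t$, the number $A$ is admissible throughout $I$, and $\Lambda_0\le\Lambda=N^{o(1)}$. We write
$$\mathcal N=\sup_{s\in I}\mathsf Y(s,\Lambda)+N^{-\delta}A.$$

**Proposition 3.2.** *Let $I=[t,(t+\tau)\wedge T]$, and suppose that $\mathcal N\prec\mathcal N^*$ for every $\Lambda$. Then $N^{\delta/4}(\mathcal N^*+N^{-\delta/2}A+\mathfrak F\,1_{T-t\le\tau})$ is admissible at time $t$.*

**Proposition 3.3.** *Let $|I|=R^{2d+8}$, and let $q_s$ be an inner solution of the forward equation on $I$. Then the average of $\mathcal E_b$ over $I$ and any box of side $R$ is at most $C\mathcal N^2$.*

*More generally, suppose that $A\ge1/N$ and $(\partial_t+L)u=\sum_bg_b+\sum_xw_x$. Assume that the $g_b=O(N^{-1})$ are odd, that $w_x=O(N^{-2})$, and that all of these functions have fixed range. Suppose the averages of $E_qg_b^2$ over boxes of side $R$ are at most $\mathsf g^2$. Then the same bound holds with $C(\mathcal N^2+\mathsf g^2)$.*

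**Proposition 3.4.** *(a) There is $T_0$ such that $\mathsf Y(t,\Lambda)\le\mathcal N/4$ for large $N$ whenever $I=[t,t+T_0N^2]\subset[0,T]$.*

*(b) Let $F=\langle f,\eta\rangle$ and $I=[t,T]$, with $|I|=O(N^2)$. Uniformly over $q\in\mathcal M(\Lambda)$ and $\mathsf l\le\Lambda R$,*
$$E_qY_{zz'}u_t=\chi(\rho(z))\big(G_t(z')-G_t(z)\big)+o(1)\,\mathsf l\,(\mathcal N+1/N).$$

These give our Lipschitz estimate. Put $\mathsf w(t)=2^{-(T-t)/(T_0N^2)}$.

**Theorem 3.5.** *For $0\le t\le T$, the number $N^{\delta/2}\mathfrak F\,\mathsf w(t)$ is admissible at time $t$, and $\mathsf Y(t,\Lambda)\le C\mathfrak F\,\mathsf w(t)$.*

*Proof.* Suppose $A\,\mathsf w(t)$ is admissible at each time $t$. Since $|u|\le CN^d$, this holds when $A$ is a large power of $N$. Let $y=\sup_t\mathsf Y(t,\Lambda)/\mathsf w(t)$. Proposition 3.4 gives
$$y\le\tfrac12(y+N^{-\delta}A)+C\mathfrak F.$$
(For $|F|\le1$ and $T-t\le T_0N^2$, use $\mathsf Y\le2$ instead.) Thus $y\le C\mathfrak F+N^{-\delta}A$ for every $\Lambda$. By Proposition 3.2 we may replace $A$ by $CN^{\delta/4}(\mathfrak F+N^{-\delta/2}A)$. Boundedly many repetitions prove the theorem. ∎

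*Proof of Theorem 1.3.* Move a particle to a reservoir by the hops of (A.4). This shows that $|\mathsf d_xu_0|\le NW$ w.o.p. under every regular measure.

Start from a regular $q$, and resample each spin from $\nu$ at rate one for time $\log^2N$. This preserves condition 2. By Hoeffding's inequality it also preserves condition 1 w.o.p., with a larger $\Lambda$. The law is therefore regular throughout, and it ends negligibly close to $\nu$. Hence
$$|E_qu_0-E_\nu u_0|\le N^{d+2}W\le N^{-1}\quad\text{for all regular }q,\tag{3.1}$$
by Theorem 3.5, provided $K$ is large. Apply this with $|F|\le1$, both to $q=\mu^N$ and to $q=P_{CN^2\log N}(\eta,\cdot)$. These are regular by Proposition 2.3(a). ∎

*Proof of Theorem 1.2.* Let $F=\langle f,\eta\rangle$. The measure $\mu^N$ is inner, and $\operatorname{Var}_{\mu^N}u_0\to0$ by (3.1). Thus $F(\eta_T)-E_{\mu^N}F$ is, up to $o(1)$ in $L^2$, the increment over $[0,T]$ of the martingale $u_t(\eta_t)$. This martingale has jumps $\nabla_bu_t$. By Proposition 3.3 and Theorem 3.5, its increment over $[0,T-T_1N^2]$ has variance at most $CN^de^{-cT_1}$.

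On the remaining interval, put $\tilde u=\langle G,\eta\rangle+\Psi_{\nabla G}$, with a corrector of fixed range $m$. By (A.6) and a summation by parts, $v=u-\tilde u$ has a source of the form allowed in Proposition 3.3, with $\mathsf g\le Cm^{-\alpha}/N$.

By Lemma 2.2(b), we have $|\tilde u-\mathcal T_B\tilde u|\prec R^{1+d/2}/N$ w.o.p. The same lemma shows that the dipoles of $\tilde u$ have expectation $\chi(\rho(z))(G(z')-G(z))+o(\mathsf l/N)$. So Proposition 3.4(b) gives $\mathcal N=o(1/N)$ for $v$, and Proposition 3.3 yields
$$\int_{T-T_1N^2}^T\sum_bE_{\mu^N}(\nabla_bv)^2\,dt\le CT_1N^d\big(m^{-2\alpha}+o(1)\big).$$

We may therefore replace the jumps $\nabla_bu$ by $\nabla_b\tilde u$. After division by $N^{d/2}$, the new martingale has jumps $O(N^{-1-d/2})$. By Lemma 2.2(b) and (A.5), its bracket converges in $L^1$ to
$$\int_0^{T_1}\!\!\int2\chi D|\nabla Q_rf|^2\,dv\,dr+O(T_1m^{-\alpha}).$$
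Linear combinations over several times and test functions are handled in the same way. The martingale central limit theorem applies, and we let $m\to\infty$ and then $T_1\to\infty$. All approximations hold in $L^2$, so the covariances converge as well. ∎

### 3.1 Strategy

The estimate runs in a circle. The oscillation $W$ controls the time-averaged energy $\mathcal E$. The energy controls the errors made in transporting a dipole to the macroscopic scale, where it obeys the linearized hydrodynamic equation. Dipoles control the slow part of the oscillation, and the fast part relaxes locally.

Each circuit gains a power of $N$ from homogenization, so the rates need no small parameter. The class of regular measures is stable under conditioning, which turns bounds on expectations into bounds that hold w.o.p.

## 4. Local Equilibrium Estimates – Proof of Proposition 2.3

A *tilt* is a path measure $\mathbb Q\le N^K\mathbb P$, where $\mathbb P$ is the law of the process. A bound on $E_{\mathbb Q}X$ that holds for all tilts holds for $X$ w.o.p. In Sections 4.1–4.3, $q_t$ denotes the marginals of a tilt. The entropy inequality and the exponential martingale give, for $\theta>0$,
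$$E_{q_t}\xi_t-E_{q_s}\xi_s\le\frac{K\log N}\theta+\int_s^tE_q\big[\partial\xi+\theta^{-1}e^{-\theta\xi}Le^{\theta\xi}\big].\tag{4.1}$$
If $\theta|\nabla_b\xi|\le1$, the last term in the bracket is at most $L\xi+C\theta\sum_b(\nabla_b\xi)^2$.

A *test function of scale $a$* is obtained from $a^{-d}\phi((\cdot-z)/a)$ by odd reflection in the faces. Here $\phi$ is supported in the unit ball and has bounded $C^5$ norm. We write $h_B(q)=H(q\,|\,\bar q\otimes\nu|_B)$, where $\bar q$ is the marginal outside $B$.

### 4.1 Conditional entropy

**Lemma 4.1.** *We have*
$$H(q_t|\nu)+c\int_s^t\mathcal D\le H(q_s|\nu)+CK\log N+CN^{d-2}(t-s).\tag{4.2}$$
*Next, fix a small $\delta'>0$. Let $R^{1/2}\le\ell\le\ell_0$ and $a=\ell N^{-\delta'}$. Suppose that $E_{q_t}\langle\varphi,\eta-\rho\rangle^2\le N^{C\delta'}\omega(a)^2$ at all times, for all test functions of scale $a$. Then*
$$\sup_Ih_B+\int_I\mathcal D_B\le N^{C\delta'}\ell^d\big(\omega(\ell)^2+\ell/\ell_0\big)\tag{4.3}$$
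*for boxes $B$ of side $\ell$ and intervals $I$ of length $\ell^2$. This holds provided that the initial law is regular, or that $I$ starts after time $C_{\delta'}\ell^2$.*

*Proof.* We smooth $q$, so all logarithmic gradients below are $O(\log N)$. Let $\xi_B=\log(q/(\bar q\otimes\nu|_B))$. Let $\xi$ be the average of $\xi_B$ over about $\ell$ nested concentric boxes, all contained in a box $B^+$ of side $O(\ell)$. Then $E_q\partial\xi=0$. Apply (4.1) with $\theta=1/12$. (Strictly, we apply it to the smoothing of $\xi$, which differs from $\xi$ by an omitted error.)

Fix a bond $b$. Call a box *far* if it contains no spin of $b$ and no spin on which $c_b$ depends. Then
$$\nabla_b\xi=\beta_b\nabla_b\log q+y_b+\operatorname{avg}_B1_{B\text{ far}}\nabla_b\xi_B,$$
where $\beta_b$ is the fraction of boxes that are not far. The odd function $y_b$ satisfies
$$|y_b|\le\frac CN+\frac C\ell\sum_B|\nabla_b\log(\bar q\otimes\nu|_B)|,$$
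where the sum runs over the $O(1)$ boxes whose boundary is near $b$. By convexity of the exponential, we may treat the three terms separately with exponent $3\theta$.

- For far $B$, summing over the spins in $B$ gives $E_qc_b(e^{\nabla_b\xi_B}-1)=0$. By concavity, the third term contributes at most zero.
- The first term contributes at most $-c\beta_b\mathcal D_b$.
- The second contributes at most $C\mathcal D_b^{1/2}(E_qy_b^2)^{1/2}+CE_qy_b^2$, by (1.2).

Taking $B=\mathbb S$ alone gives (4.2).

We now bound $y_b$. If both ends of $b$ are outside $B$, convexity gives $E_q(\nabla_b\log\bar q)^2\le C\mathcal D_b\log^2N$.

Suppose instead that $b$ joins $B$ to a site $z\notin B$. Take a probability bump $\varphi$ of scale $a$ in $B$ near $z$. Fix the other outside spins. Let $P_1,P_0$ be the masses of $\eta_z=1,0$, and let $m_1,m_0$ be the corresponding conditional means of $\langle\varphi,\eta\rangle$. Swapping $z$ with a site drawn from $\varphi$, and summing over the fixed spins, gives
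$$\sum\Big(\sqrt{P_1(1-m_1)}-\sqrt{P_0m_0}\Big)^2\le\sum_y\varphi(y)\mathcal D_{zy}.$$
Replace $m_1$ and $m_0$ by $\rho(z)$, using the hypothesis. We obtain
$$E_q\big(\nabla_b\log(\bar q\otimes\nu|_B)\big)^2\le C\log^2N\Big(N^{C\delta'}\omega(a)^2+\frac aN+\sum_y\varphi(y)\mathcal D_{zy}\Big).$$
By (A.2), $\sum_z\sum_y\varphi(y)\mathcal D_{zy}\le Ca^2\mathcal D_{B^+}$. Let $M$ denote the right side of (4.3), and let $B$ lie in all of the nested boxes. Since $h_B$ increases with $B$, for $t-s\le2\ell^2$ we get
$$h_B(t)+c\int_s^t\mathcal D_B\le h_{B^+}(s)+N^{-\delta'/2}\int_s^t\mathcal D_{B^+}+M.$$

Let $E$ be the supremum of $\int_I\mathcal D_B$ over boxes and intervals. If $I$ starts before time $\ell^2$, take $s=0$ and use condition 2. Otherwise, choose $s$ in the preceding interval with $\mathcal D_{B^+}(s)\le CE/\ell^2$. Then (A.3) gives $h_{B^+}(s)\le CN^{-2\delta'}E+M$. Hence $E\le CN^{-\delta'/2}E+CM$, which proves (4.3).

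Without information on the initial law, iterate this inequality over $O(1/\delta')$ successive intervals, starting from $E\le CN^{d+2}$. ∎

### 4.2 The macroscopic profile

**Lemma 4.2.** *There is $\gamma>0$ such that, for every initial law and every tilt,*
$$E_{q_t}\mathcal Z\le e^{-ct/N^2}E_{q_0}\mathcal Z+CN^{-3\gamma}.$$

*Proof.* We work in a window of length $N^2$, and averages are over this window and over $\mathbb S$. By (4.2), $\operatorname{avg}\mathcal D_b\le CN^{-2}$.

Let $w(x)\in[0,1]$ be the mean of $\eta$ at time $\ell_*^2$ along the walk started at $x$ and absorbed at the faces, where $\eta$ is given the values $\rho_\pm$. Then $w-\rho=p_{\ell_*^2}(\eta-\rho)+O(\ell_*^2/N^2)$.

Suppose $X$ is an average of differences $\eta_y-\eta_{y'}$. Applying (1.2) to the odd part of $(\eta_y-\eta_{y'})X$ gives
$$E_qX^2\le C\operatorname{avg}\big(\mathcal D_{yy'}+\sup|\nabla_{yy'}X|\big).$$
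With $\bar\eta_a$ the density in a box of side $a=N^{1/(4d)}$, this yields
$$\operatorname{avg}E_q|\nabla w|^2\le CN^{-2},\qquad\operatorname{avg}E_q(\bar\eta_a-w)^2\le Ca^{-d}+C\ell_*^2/N^2.\tag{4.4}$$

Let $\xi=N^{d+2}\mathcal Z$ and $\varphi=2p_{\ell_*^2}(-\Delta)^{-1}(\eta-\rho)$. Then $|\nabla\varphi|\le CN$, $\operatorname{avg}|\nabla^2\varphi|^2\le C$, and
$$L\xi=\sum_bc_b\pi_b\nabla_b\varphi+O(N^d\ell_*^{-d}).$$

Apply (A.6) with the field $\nabla\varphi$, with $w$ in place of $\rho$, and with $m$ a small power of $N$. These coefficients are random. However, they vary on scale $\ell_*$, and one swap changes them by a relative amount $O(\ell_*^{-d-1})$. The corrector is also a sum of odd functions. So the action of $L$ on the coefficients only adds odd terms of size $Nm^C/\ell_*$, and a total error $O(N^{d-1})$.

By (A.1) in boxes of side $a$, the equivalence of ensembles and (4.4), the local law is on average within a negative power of $N$ of the Bernoulli law of density $w$. Hence $\operatorname{avg}E_qg_b^2\le CN^2m^{-2\alpha}$. By (1.2), we may replace $L(\xi+\Psi_{\nabla\varphi})$ by $\sum_bV_b\pi_b$, where $V=D(w)\nabla\varphi$. The error is $N^{d-c}$ on time average.

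Now $-\nabla w$ is an average of $\pi$ on scale $\ell_*$, and $\operatorname{avg}E_q|\nabla V|^2\le C$ by (4.4). So (1.2) allows us to replace $\pi_b$ by $-\nabla_bw$ with an error of the same form. The layer of width $\ell_*\log N$ along the faces is discarded by Cauchy–Schwarz.

Finally, $\Theta(\rho)$ is affine and $w=\rho$ on the faces. Up to errors $N^{d-c}$, we therefore have
$$-\sum_b\nabla_b\varphi\,\nabla_b\Theta(w)=\sum_x\Delta\varphi\,\big(\Theta(w)-\Theta(\rho)\big)\le-c\sum_x(w-\rho)^2\le-cN^d\mathcal Z.$$
Use (4.1) for $\xi+\Psi_{\nabla\varphi}$ with $\theta=N^{-3}$. For some $\gamma>0$, and all $s<t$ in the window,
$$E_{q_t}\mathcal Z\le E_{q_s}\mathcal Z-cN^{-2}\int_s^tE_q\mathcal Z+N^{-3\gamma}.$$
Iterating over windows proves the lemma. ∎

### 4.3 Descent to small scales

**Lemma 4.3.** *Suppose condition 1 holds initially with $\Lambda\le N^{\gamma/2}$, and fix a small $\delta'>0$. For test functions of scale $a\ge R^{2/3}$, we have w.o.p.*
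$$|\langle\varphi,\eta_t-\rho\rangle|\le N^{C\delta'}\omega(a).$$
*This holds for $t\ge C_{\delta'}\ell_0^2$, and for all $t$ if the initial law is regular.*

*Proof.* Put $a_j=N^{1-\gamma_1-j\delta'}$. We prove the bound $C_jN^{C_1\delta'}\omega(a)$ for $a\ge a_j$ by induction, with $C_1$ independent of $j$. For $j=0$ it follows from Lemma 4.2, because
$$|\langle\varphi,\eta-\rho\rangle|\le C(N/a)^{1+d/2}\mathcal Z^{1/2}+C\ell_*/a.$$

Assume the bound for $j$. Then (4.3) holds at scale $a_jN^{\delta'}$ for every tilt. Take $\varphi$ of scale $a\in[a_{j+1},a_j]$, centered at $z$. Put $D_0=D(\rho(z))$ and $\varphi_s=p_{D_0(t-s)}\varphi$ for $t-a_j^2\le s\le t$.

At the left endpoint, $\varphi_s$ is a combination of test functions of scale $a_j$ with bounded total weight, so the induction hypothesis applies. If time $0$ is reached first, use Lemma 2.2(b) instead. Moreover,
$$(\partial_s+L)\langle\varphi_s,\eta-\rho\rangle=\sum_b\nabla_b\varphi_s\,(c_b-D_0)\pi_b+O\Big(\sum_b|\nabla_b\varphi_s|/N\Big).$$
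The last term integrates to $O(N^{-\gamma_1})$.

Add the corrector $\Psi_{\nabla\varphi_s}$, with range $m=a^c$, and cut it off smoothly within time $a^2/m$ of both endpoints. By (A.6), the first sum becomes a sum of odd functions. By the entropy bound in (4.3) and Pinsker's inequality, their mean square is a negative power of $a$ times that of $\nabla\varphi_s$, up to a factor $N^{C\delta'}$. By (1.2) and (4.3), they contribute at most $a^{-c'}N^{C\delta'}\omega(a)$. This is at most $\omega(a)$ when $\delta'$ is small.

Apply (4.1) with $\theta=a^{d/2}$. Its remaining terms are at most $N^{C_1\delta'}a^{-d/2}$. This closes the induction. ∎

*Proof of Proposition 2.3(a),(b).* Lemmas 4.1 and 4.3 give (4.3) for every $\delta'>0$ and $R\le\ell\le\ell_0$. This proves (b).

Let $q_t$ now be the untilted law. Suppose that conditioning on the event $\{\log(q_t/(\bar q_t\otimes\nu|_B))>M\}$ is a tilt. By data processing, the conditioned law has $h_B\ge M$. So (4.3) bounds this logarithm w.o.p. Restricting $q_t$ to the good events gives condition 2, with a constant $N^{o(1)}$. Smaller boxes follow from boxes of side $R$.

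For $t\ge\ell_1^2/2$, this constant does not depend on $\Lambda$. At such times Lemma 4.2 also gives $\mathcal Z\le\Lambda N^{-2\gamma}-N^{-3\gamma}$ w.o.p. Together with Lemma 2.2(a), this proves the inner property. The other claims in (a) follow from Lemma 4.2. ∎

### 4.4 The Dirichlet form at large scales

*Proof of Proposition 2.3(c).* By (4.2), each interval of length $N^{2-\gamma_1}$ contains a time with $\mathcal D\le CN^{d-2+\gamma_1}$. Apply (A.3) at such a time with cells of side $N^{1-\gamma_1}$, using the $j=0$ estimate of Lemma 4.3. Then apply (4.2). This gives $H(q_t|\nu)\le CN^{d-\gamma_1}$ for $t\ge N^{2-\gamma_1}$. By Pinsker's inequality, local functions of range $m=N^{\gamma_2}$ may then be averaged under $\nu$.

Put $h=\sqrt q$, $\bar h_b=\frac12(h+\sigma_bh)$ and $\tilde{\mathcal D}=\sum_b\sum_\eta c_b(\nabla_bh-\frac12\bar h_b\nabla_bU)^2$. Use $\nabla q\,\nabla\log q\ge4(\nabla h)^2$ and complete the square. This gives
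$$\frac d{dt}\big(H(q|\nu)-E_q\Psi_{\nabla\lambda}\big)\le-2\tilde{\mathcal D}+E_q\sum_bc_b\Big(\nabla_bU+\tfrac12(\nabla_bU)^2\Big).$$

By (A.6) and (1.2), the linear term equals $E_q\sum_bD(\rho)\nabla_b\lambda\,\pi_b$, up to $CN^{d-2}m^{-\alpha}$ on time average. After a summation by parts this is $-\sum_x\chi D|\nabla\lambda|^2$, to the same accuracy. By (A.5), the quadratic term equals $+\sum_x\chi D|\nabla\lambda|^2$, again to this accuracy.

Thus $\int\tilde{\mathcal D}\le CN^dm^{-\alpha}$ over any window of length $N^2$. Since $\kappa\ll\gamma_3\ll\gamma_2$, the first two bounds in (c) follow.

For the third bound, apply (A.4) to $\sqrt{qe^{-U}}$ with weight $e^U$, moving a particle from $x$ to a ghost. The weights of all configurations visited are comparable, because they differ by boundedly many flips and one short rearrangement. Using (A.2) within each hop gives
$$\sum_x\|\sqrt{q^x}-\zeta_x\sqrt q\|^2\le CN^2\tilde{\mathcal D}+m^CN^{d-2}.$$
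∎

## 5. Regularity Estimates – Proofs of Propositions 3.2 and 3.3

In this section $A$ is admissible and measures are regular. Hence every rearrangement within a box of side $N^{o(1)}R$ changes $u$ by $O(W)$ w.o.p.

**Lemma 5.1.** *Let $\mathcal T$ permute the spins within cells of side $a$ that tile a box $B$ of side at most $N^{o(1)}R$. Then, for $x,y\in B$,*
$$E_q(u-\mathcal Tu)^2\le Ca^2(\mathcal E_B+W^2\mathcal D_B),\qquad\mathcal E_{xy}\le C|x-y|\sum_{b\in\text{path}}(\mathcal E_b+W^2\mathcal D_b).$$
*In the second bound, $y$ may be a ghost if $B$ touches a face.*

*Proof.* Let $w=u-\mathcal Tu$. For bonds inside cells, $\|\nabla_b(w\sqrt q)\|^2\le C(\mathcal E_b+W^2\mathcal D_b)$. Also $\mathcal T(w\sqrt q)=\mathcal T(w(\sqrt q-\mathcal T\sqrt q))$. Apply (A.1) to $w\sqrt q$ and to $\sqrt q$. For the second bound, take $w=u-\mathcal T_Bu$ and apply (A.2) to the same two functions. ∎

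### 5.1 A Caccioppoli inequality

Put $V_B=E_q\operatorname{Var}_q(u\,|\,\mathcal F_B)$, which increases with $B$. Given a box $B_0$ of side $\ell\in[R,N^{o(1)}R]$, take about $\ell$ nested enlargements $B$ of it. We arrange that either all of them touch a face or none does. They and their neighborhoods lie in a box $B^+$ of side $O(\ell)$.

For $a\in\{r_*,r_1\}$, define
$$\mathsf C^2=\max E_q\operatorname{Cov}_q(\langle\varphi,\eta\rangle,u\,|\,\mathcal F_B)^2,\qquad\mathcal K=\mathcal E_{B^+}+W^2\mathcal D_{B^+}.$$
The maximum is over these boxes and over the probability bumps of scale $a$ in them.

**Lemma 5.2.** *Let $q_s$ be a curve of smoothed regular measures. Suppose it solves the forward equation up to a remainder $\mathfrak r$ with $|\mathfrak r|\le N^Cq$. Then*
$$V_{B_0}(t)+\int_t^{t'}\mathcal E_{B_0}\le V_{B^+}(t')+C\int_t^{t'}\Big[\mathcal K^{1/2}\Big(\frac a\ell\mathcal K^{1/2}+\ell^{d/2-1}\mathsf C\Big)+W^2\|\mathfrak r\|_1\Big].$$

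*Proof.* Let $\bar u=E_q[u|\mathcal F_B]$ and $w=u-\bar u$. Then $|w|\le CW$ w.o.p., and by smoothing the same holds at neighboring configurations. Since $E_q[w\,\partial_s\bar u]=0$,
$$\partial_sV_B=\sum_bE_qc_b\big[(\nabla_bw)^2-2w\nabla_b\bar u\big]+\sum_\eta\mathfrak r\,w^2.$$

Bonds inside $B$ contribute at least $\mathcal E_b$. Far bonds contribute a nonnegative amount, because $c_b\nabla_b\bar u$ is $\mathcal F_B$-measurable. For a bond near $\partial B$, symmetrize under $\sigma_b$. The contribution becomes
$$\tfrac12\sum_\eta c_b\big[(q+\sigma_bq)\nabla_bw\,\nabla_bu+(w+\sigma_bw)\nabla_bq\,\nabla_b\bar u\big].$$
This is at least $-C(\mathcal E_b+W^2\mathcal D_b)^{1/2}(E_q(\nabla_b\bar u)^2)^{1/2}$.

To estimate $\nabla_b\bar u$ we use an elementary fact. Let $\mathfrak m,\mathfrak m'$ be finite measures of masses $M,M'$, and let $f,f'$ be within $W$ of a common constant. Then
$$(M+M')\Big|\frac{\mathfrak m(f)}M-\frac{\mathfrak m'(f')}{M'}\Big|^2\le C(\mathfrak m+\mathfrak m')\big((f-f')^2\big)+CW^2\|\sqrt{\mathfrak m}-\sqrt{\mathfrak m'}\|^2.\tag{5.1}$$
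To see this, assume $M\ge M'$ and insert $\mathfrak m(f')/M$.

If $b$ lies outside $B$, apply (5.1) to $q$ and $\sigma_bq$ on each atom of $\mathcal F_B$. This gives $E_q(\nabla_b\bar u)^2\le C(\mathcal E_b+W^2\mathcal D_b)$.

Suppose $b$ joins $B$ to $z\notin B$, and take a bump $\varphi$ in $B$ near $z$. Fix an atom on which $\eta_z=1$. Consider pairs $(y,\eta)$ with $\eta$ in this atom and $\eta_y=0$, and take
$$\mathfrak m=\varphi(y)\,q,\qquad\mathfrak m'=\varphi(y)\,\sigma_{zy}q,\qquad f=u,\qquad f'=\sigma_{zy}u.$$
The two normalized means are the values of $\bar u$ on the two atoms joined by $b$, biased by $\langle\varphi,1-\eta\rangle$ and $\langle\varphi,\eta\rangle$ respectively. These weights are bounded below w.o.p., so each bias is at most a constant times the conditional covariance. Therefore
$$E_q(\nabla_b\bar u)^2\le C\sum_y\varphi(y)(\mathcal E_{zy}+W^2\mathcal D_{zy})+C\mathsf C^2.$$

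Each bond is near the boundary of $O(1)$ boxes. By Lemma 5.1 and (A.2),
$$\ell^{-2}\sum_B\ \sum_{b\text{ near }\partial B}E_q(\nabla_b\bar u)^2\le C(a/\ell)^2\mathcal K+C\ell^{d-2}\mathsf C^2.$$
Average over $B$ and apply Cauchy–Schwarz. ∎

Take $a=r_1$ and $t'-t\le\tau$. Lemma 2.2(b) gives $\mathsf C\prec Wr_1^{-d/2}$, and hence
$$V_{B_0}(t)+\int\mathcal E_{B_0}\le V_{B^+}(t')+N^{-\delta+o(1)}\Big(W^2+\int\mathcal K\Big)+CW^2\int\|\mathfrak r\|_1.\tag{5.2}$$
Now use $V\le CW^2$, take the supremum over boxes, and absorb the energy term. On intervals of length at most $\tau$, this gives
$$\int\mathcal E_B\prec W^2\Big(1+\sup_{B'}\int\mathcal D_{B'}+\int\|\mathfrak r\|_1\Big).\tag{5.3}$$
For a true solution, the right side is $\prec W^2$ by Proposition 2.3(b). In particular, space-time averages of $\mathcal E_b+W^2\mathcal D_b$ on scales at least $R$ are at most $N^{C\delta}A^2$.

### 5.2 Proof of Proposition 3.2

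*The slow part.* Tile a box $B$ of side $N^{o(1)}R$ by cells of side about $r$, and put $\bar w=\mathcal Tu-\mathcal T_Bu$. We claim that, w.o.p. under all regular measures,
$$|\bar w|\prec R^{1+d/2}\mathcal N^*.\tag{5.4}$$

On each cell choose a convex combination $a$ of marks whose $\ell^2$ distance from the uniform weight is at most $Cr^{-d/2}(r_*/r)^{1/2}$. Take two cells with densities $\bar\eta,\bar\eta'$. Let $\Delta$ be the change of $\mathcal Tu$ when one particle is moved from the first cell to the second. Then
$$\mathcal TY_{a\otimes a'}u=\bar\eta(1-\bar\eta')\Big(\Delta+O\big(r^{-d/2}(r_*/r)^{1/2}W\big)\Big).$$
The error is the covariance, under $\mathcal T$, of $u$ with the weights $\langle a,\eta\rangle$ and $\langle a',\eta\rangle$. Thus $|\Delta|\prec R\mathcal N^*$ w.o.p. If $B$ touches a face, the same holds for moves between a cell and the reservoir.

Let $q_\varsigma$ evolve from a regular $q$ under the generator $|B|^{-1}\sum_{x,y\in B}\nabla_{xy}$. If $B$ touches a face, let it evolve instead by rate-one ghost swaps at all sites of $B$. Either dynamics has spectral gap at least one, and every $q_\varsigma$ is regular. By condition 2, $q_\varsigma$ is negligibly close to $\mathcal T_Bq$ at a time $N^{o(1)}$, and its Fisher information has time integral $\prec1$. By (1.2) and Cauchy–Schwarz,
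$$|E_q\bar w|\prec|B|^{1/2}R\mathcal N^*.$$
This proves (5.4).

*The fast part.* Let $q$ be regular at time $t$, and start the process from $\frac12(q+\mathcal T_{B_0}q)$. For this law,
$$V_{B_0}(t)\ge\tfrac14\big|E_q(u-\mathcal T_{B_0}u)\big|^2.$$
If $T-t\ge\tau$, use (5.3) to choose $t'\le t+\tau$ at which $\mathcal K\prec W^2/\tau$. Lemma 5.1 and (5.4) give
$$V_{B^+}(t')\prec\frac{r^2}\tau W^2+R^{d+2}(\mathcal N^*)^2.$$
If $T-t\le\tau$, take $t'=T$. Then $V_{B^+}(T)\prec R^{d+2}\mathfrak F^2$ by Lemma 2.2(b).

In both cases, (5.2) yields
$$|E_q(u-\mathcal T_{B_0}u)|\prec R^{1+d/2}\big(\mathcal N^*+N^{-\delta/2}A+\mathfrak F1_{T-t\le\tau}\big).$$
Since $q$ is an arbitrary regular measure, this bound holds w.o.p. Smaller boxes follow from boxes of side $R$. ∎

### 5.3 Proof of Proposition 3.3

Use Lemma 5.2 with $\ell=R$ and $a=r_*$. Proposition 2.3(b), at scale $R^{d+4}$, gives $\int_I\mathcal D_{B^+}\prec1$. By (A.1), replacing $q$ by $\mathcal T_Bq$ in $\mathsf C$ costs at most $CWR\,\mathcal D_B^{1/2}$.

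Suppose $B$ does not touch a face, and let $a$ be a nearly uniform combination of marks in $B$, as in Section 5.2. Since $\mathcal T_BY_{xy}u=\mathcal T_B[(\eta_y-\eta_x)u]$,
$$\operatorname{Cov}_{\mathcal T_B}(\langle\varphi,\eta\rangle,u)=-\mathcal T_BY_{\varphi\otimes a}u+O\big(R^{-d/2}(r_*/R)^{1/2}W\big).$$
If $B$ touches a face, the same identity holds with the reservoir in place of $a$ and no error. Because $q$ is inner, these dipoles are at most $CR\mathcal N$ w.o.p. under $\mathcal T_Bq$.

Let $e$ be the supremum over boxes of the average to be estimated. Dividing Lemma 5.2 by $R^d|I|$ gives
$$e\le C(e^{1/2}+\mathcal N)\big((r_*/R)e^{1/2}+\mathcal N\big)+\mathcal N^2.$$
Hence $e\le C\mathcal N^2$.

A source adds $2E_q[w(\sum g_b+\sum w_x)]$ to $\partial_sV_B$, and only the terms whose support meets $B$ contribute. We have $E_q[wg_b]=-\frac12\sum g_b\nabla_b(qw)$. With the bounds on $\nabla_b\bar u$ above, the odd terms add $C\mathsf g(e^{1/2}+\mathcal N)$ to the right side. The remaining terms add $O(W/N^2)=o(\mathcal N^2)$. ∎

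## 6. Boltzmann–Gibbs Principle I – Small Scales

Fix $q\in\mathcal M(\Lambda)$ at time $t$ and a dipole of length $\mathsf l$. Divide later times into windows: first $t+[0,\mathsf l^2]$, to which we assign the scale $\ell=\mathsf l$, and then $t+[\ell^2,4\ell^2]$ for $\ell=2^j\mathsf l$. If a window is cut short by $T$, we still normalize averages by its full length.

Let $\mathfrak s^2$ bound the averages of $\mathcal D_b$ over the window and over boxes of side $\ell$. Since $d\ge2$, Proposition 2.3 allows us to take
$$\ell\mathfrak s\prec R^{-1}\quad(\ell<\ell_1),\qquad\ell\mathfrak s\le C\ell/N\quad(\ell\ge\ell_1).\tag{6.1}$$
Define
$$\Gamma_x=\sum_{b\text{ near }x}(\nabla_bu)^2+R^{-d-2}\sum_{|x'-x|\le R}(\nabla_{xx'}u)^2.$$
If $x$ is within distance $R$ of a face, we add $R^{-2}(\nabla_{xg}u)^2$, where $g$ is a ghost. Put $c_0=1/(d+3)$, and let
$$\mathfrak e=R^{1-c_0}N^{C\delta}A\quad(\ell<\ell_1),\qquad\mathfrak e=C\mathcal N\quad(\ell\ge\ell_1).$$

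**Lemma 6.1.** *Average over the window, and over $x\ne y$ in two boxes of side $\ell$ at distance at most $n\ell$, where $n\ge1$. Then*
$$E_{q^{x,y}}\Gamma_x\le\mathfrak e^2,\qquad\mathcal E_{xy}\le Cn^2\ell^2\mathfrak e^2.$$
*Either flip may be omitted, and $y$ may be a ghost.*

*Proof.* We have $\Gamma_x\le CW^2$ w.o.p. For $\ell\ge\ell_1$, the last bound in Proposition 2.3(c) replaces $q^{x,y}$ by $Cq$, with error $CW^2N^{-\gamma_3}$. The first claim then follows from Proposition 3.3 and Lemma 5.1.

For $\ell<\ell_1$, we prove the first claim on all intervals of length $\tau$ and all pairs of boxes of side $R$. Tile these boxes by cells of side $a=R^{1-c_0}$. For each pair of cells, let $\hat q$ be the average of $q^{x,y}$ over $x$ in one cell and $y$ in the other.

Averaged flips commute with swaps inside a cell, and a flip changes only nearby rates. So $\hat q$ solves the forward equation with a remainder satisfying
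$$\|\mathfrak r\|_1\le\frac Ca+C\big(a^{-d}\mathcal D_{\rm cells}\big)^{1/2},$$
where $\mathcal D_{\rm cells}$ is the Dirichlet form of $q$ near the two cells. Also $\mathcal D_B(\hat q)\le2\mathcal D_B(q)+C/a$. By (5.3) and Lemma 5.1, the average of $E_{\hat q}\Gamma_x$ over the cell and the interval is $\prec W^2a^{-d-1}$.

W.o.p., a positive fraction of the pairs $(x',y')$ in the two cells have $\eta_{x'}=\eta_x$ and $\eta_{y'}=\eta_y$. For such a pair, the two double flips differ by $\sigma_{xx'}\sigma_{yy'}$. Hence $\sqrt{q^{x,y}}\le C\sqrt{\hat q}+\Delta$. By (A.2), $\|\Delta\|^2\prec a^2R^{-d}/\tau$ on average over the boxes and the interval. Altogether we obtain
$$W^2\big(a^{-d-1}+a^2R^{-d}/\tau\big)N^{o(1)}\le\mathfrak e^2.$$

The second claim follows from the first and (A.4). There are $O(n\ell/R)$ hops, and each costs $CR^2\mathfrak e^2$. ∎

For odd functions $g_b$, put $\mathcal O_g=\sum_bg_b\nabla_b$. Its adjoint for counting measure satisfies $\mathcal O_g^*1=-2\sum_bg_b$.

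**Lemma 6.2.** *Let $V$ be a vector field on the window, supported in a box of side $\ell$. Suppose that $|V|\le1$ and that $V$ is smooth on the parabolic scale $\ell N^{-C\delta}$. Then*
$$\Big|\int\sum_bV_b\,E_q\big[(c_b-D(\rho))\pi_b\nabla_bu\big]\Big|\le\ell^{d+2}R^{-c}A,$$
*where $c>0$ does not depend on $\delta$.*

*Proof.* Let $m$ be a small power of $R$. Call an operator $\mathcal P$ *null* if $\mathcal P1=\mathcal P^*1=0$ and $\mathcal P$ is a combination, with coefficients $O(m^C)$, of products of at most two swaps in a box $B$ of side $O(m)$ away from the faces.

For a null operator, $E_q\mathcal Pu=\sum_\eta(\mathcal P^*q)(u-\mathcal T_Bu)$, and $\mathcal P^*q$ is a combination of differences of $q$. By Lemma 5.1,
$$|E_q\mathcal Pu|\le m^C\big(\mathcal D_B^{1/2}\mathcal E_B^{1/2}+W\mathcal D_B\big).\tag{6.2}$$

Take $\psi=\sum_b\beta_b$ and $\mathsf v$ from Lemma A.2. The following two operators are null:
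$$\mathcal P_1=[L,\mathcal O_\beta]+\sum_bc_b(\nabla_b\psi)\nabla_b,\qquad\mathcal P_2=\sum_{b\in Q^*}(c_b\nabla_b\mathsf v-\pi_be_b)\nabla_b.$$
With $g$ as in (A.6),
$$\sum_bV_b(c_b-D)\pi_b\nabla_b=\mathcal O_g+\sum_xV(x)\cdot\tau_x\big([L,\mathcal O_\beta]-\mathcal P_1+D|Q|^{-1}\mathcal P_2\big).$$

By Cauchy–Schwarz and (5.3), we may first cut $V$ off within time $\ell^2/m$ of the ends of the window. The three types of term are then bounded as follows.

- Since $\frac d{ds}E_q\mathcal O_\beta u=E_q[L,\mathcal O_\beta]u$, the commutator can be integrated by parts in time. This gains a factor $m^C\ell^{-2}$.
- By (6.2), the null terms gain a factor $m^CR^{-1-d/2}$.
- By (A.5) and Lemma 2.2(b), the average of $E_qg_b^2$ is $O(m^{-2\alpha})$. So the term $\mathcal O_g$ gains a factor $m^{-\alpha}$.

Each gain multiplies $\ell^{d+2}N^{C\delta}A$. ∎

We now transport the dipole. Let $D_0=D(\rho(z))$. Let $\phi^1_s,\phi^2_s$ be the laws at time $s$ of walks with generator $D_0\Delta$, started at time $t$ from $\varphi_z,\varphi_{z'}$ and absorbed by the reservoirs. Let $k_s$ be $\phi^1_s\otimes\phi^2_s$, with its symmetric part cut off smoothly during the first window.

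By the method of images, on the window of scale $\ell$ the kernel $k$ has total mass at most $C\mathsf l/\ell$. It has Gaussian tails and is smooth on scale $\ell$. In the first window, the smoothness bounds lose a factor $N^{C\delta}$.

**Lemma 6.3.** *Fix $\varepsilon>0$. For $t\le t'\le(t+2\varepsilon^2N^2)\wedge T$ and large $N$,*
$$|E_qY_{zz'}u_t-E_{q_{t'}}Y_{k_{t'}}u_{t'}|\le C\mathsf l\big(\varepsilon\mathcal N+R^{-c}A\big).$$

*Proof.* We have $\frac d{ds}E_qY_ku=E_q(Y_{\partial_sk}+[L,Y_k])u$. Let $b$ act on sites as a transposition. Then
$$[c_b\nabla_b,Y_k]=c_b\sigma_b\sum_{x,y}\big(k(x,y)-k(bx,by)\big)Y_{xy}+\sum_{x,y}k(x,y)\eta_x(1-\eta_y)(c_b-\sigma_{xy}c_b)\sigma_{xy}\nabla_b.\tag{6.3}$$
For a boundary bond this holds with $k=0$ at its ghost. We bound the contribution of each window.

*Nearby marks.* Terms with $|x-y|=O(1)$ involve only short swaps, and have total weight $O(\mathsf l\,\ell^{-1-d})$ up to the loss in the first window. By (5.3) they contribute at most $\mathsf l\,\ell^{1-d}N^{C\delta}A$. We ignore them from now on.

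*Change of rates.* The second sum in (6.3) is odd. By (1.2) and Lemma 6.1, it contributes at most $C\mathsf l\,(\ell\mathfrak s)\,\mathfrak e$.

*The cutoff.* We have $E_q(Y_{xy}+Y_{yx})u=E_q\nabla_{xy}u$, whose absolute value is at most $\mathcal D_{xy}^{1/2}\mathcal E_{xy}^{1/2}$. By (A.2) and Lemma 6.1, the cutoff contributes at most $C\mathsf l\,(\ell\mathfrak s)\,\mathfrak e$.

*Motion of a mark.* The two marks are treated in the same way, with particles and holes exchanged. For $b=(x,x')$ put $Z=(Y_{x'y}-Y_{xy})u$. After a summation by parts, the first mark contributes
$$\sum_{b,y}\nabla_bk(\cdot,y)\,(c_b\sigma_b-D_0)Z.$$
Checking the four values of $(\eta_x,\eta_{x'})$ gives
$$Z=-(1-\eta_y)\Big[\eta_x\eta_{x'}(\partial_bu)^{\eta_y=1}+\tfrac12\pi_b^2\,\partial_bu\Big]+Z^{\rm odd}.$$
On $\{\eta_x=1,\eta_{x'}=0\}$ we have $|Z^{\rm odd}|\le|\nabla_{xy}u|+|\nabla_bu|$. By (1.2) and Lemma 6.1, the odd part contributes at most $C\mathsf l\,(\ell\mathfrak s)\,\mathfrak e$.

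In the even part, list the spins in the order $x,x',y$, and replace $q(1,1,0)$ by $\frac12(q(0,1,1)+q(1,0,1))$. The error is controlled by $\mathcal D_{xy}^{1/2}\big(E_{q+q^{x,y}}(\nabla_bu)^2\big)^{1/2}$ and the same expression with $x'$. So it too contributes at most $C\mathsf l\,(\ell\mathfrak s)\,\mathfrak e$. What remains is
$$-\tfrac12\sum_b\Big(\sum_y\nabla_bk(\cdot,y)\Big)E_q\big[(c_b-D_0)\pi_b\nabla_bu\big].$$
Replacing $D_0$ by $D(\rho)$ costs $C\mathsf l\,(\ell/N)\,\mathfrak e$. After a partition of unity, Lemma 6.2 bounds the rest by $\mathsf lR^{-c}A$.

Finally, sum over the $O(\log N)$ windows using (6.1). Those with $\ell<\ell_1$ give $\mathsf lR^{-c}A$. The others give $C\mathsf l\,\mathcal N\sum_\ell\ell/N\le C\mathsf l\,\varepsilon\mathcal N$, together with another $\mathsf lR^{-c}A$. ∎

## 7. Boltzmann–Gibbs Principle II – Proof of Proposition 3.4

Divide $u$ by $N\mathcal N$ in case (a), and by $N\mathcal N+1$ in case (b). We may thus assume $\mathcal N\le1/N$. Take any sequences of times $t$, measures $q\in\mathcal M(\Lambda)$ and dipoles. Pass to a subsequence along which $|I|/N^2$ and the normalizing factor of $f$ converge. Define
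$$\Phi^N(s,x)=\rho(x)^{-1}E_{q_s}\mathsf K_xu_s,$$
and measure macroscopic time from $t$.

**Lemma 7.1.** *Away from the initial time, $\Phi^N$ is bounded in $L^2$ by a constant $C$ on each macroscopic interval of length one. Every weak limit $\Phi$ lies in $L^2_{\rm loc}H_0^1$ and solves*
$$\partial_s\Phi+D(\rho)\Delta\Phi=0.$$
*In case (b), its terminal value is the normalized $f$.*

*Proof.* Apply Lemma 6.1 with a ghost. It shows that the average of $E_q(\mathsf d_xu)^2$ over the layer within distance $aN$ of the faces is at most $Ca^2$. This gives the $L^2$ bound. It also gives the boundary condition, once we know that $\nabla\Phi\in L^2_{\rm loc}$.

We use Proposition 2.3(c) repeatedly. It lets us move flips across $E_q$ as we would under $\nu$, and replace $\nabla_bq$ by $q\nabla_bU$. The errors are small because $|\nabla_bu|\le CW$, $|\mathsf d_xu|\le NW$ and $NW\le R^C$.

*Step 1: microscopic gradients.* By Proposition 3.3 and Lemma 2.2(b), along a subsequence and for every local $h$,
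$$NE_q\big[\tau_xh\,\nabla_{(x,x+e_i)}u\big]\rightharpoonup E_\rho[h\,\xi_i]$$
weakly in the macroscopic variables, with $\xi$ square integrable.

Gradients sum to zero around closed loops of swaps, so $\xi$ defines a closed, shift-covariant form. Apply (6.2) to $\mathcal P_1$ for a fixed $\psi$, and integrate the commutator by parts in time. This gives $\sum_iE_\rho[c_i\xi_i\sum_x\nabla_{b_i}\tau_x\psi]=0$ for all local $\psi$ with zero canonical means.

By the closed-form theorem quoted in Section A.3, $\xi_i=P\cdot\mathsf f_i^\infty$ for a square integrable vector field $P$. The same description holds after composition with finitely many flips.

*Step 2: flips.* For $b=(x,x')$, write $u(\cdot,\cdot)$ as a function of $(\eta_x,\eta_{x'})$. Then
$$(\mathsf K_x-\mathsf K_{x'})u=-\big(\eta_x\eta_{x'}+\tfrac12\pi_b^2\big)\partial_bu+\pi_b\Xi,\qquad\Xi=\tfrac12\big(u(1,0)+u(0,1)\big)-u(0,0).$$
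Let $B$ be the box of side $R$ centered at $x$. On $\{\pi_b\ne0\}$ and on $\{\eta_x=1\}$ respectively, $\Xi$ and $\mathsf d_xu$ agree up to $O(W)$ with the same $\mathcal F_B$-measurable function. This function is the change of $\mathcal T_Bu$ caused by the last particle in $B$.

By (A.1), the conditional law given $\mathcal F_B$ is nearly uniform. Thus, for fixed local $h$, the expectation $E_q[\tau_xh\,\pi_b^2\,\Xi]$ converges weakly to $E_\rho[h\pi_{b_i}^2]\,\Phi$. Use (1.2), and by (A.5) approximate $\nabla_bU$ in $L^2$ using correctors of fixed range. We obtain
$$NE_q[c_b\pi_b\Xi]\rightharpoonup-D\,\partial_i\rho\,\Phi,\qquad NE_q[\pi_b\Xi]\rightharpoonup-\partial_i\rho\,\Phi.$$
With Step 1, the expectation of the identity above gives $\nabla(\rho\Phi)=\rho P+\Phi\nabla\rho$. That is, $P=\nabla\Phi$.

*Step 3: the equation.* Let $\mathcal A=\sum_x\phi(s,x)\mathsf K_x$, with $\phi$ smooth and supported away from the faces. Then $\frac d{ds}E_q\mathcal Au=E_q(\partial_s\mathcal A+[L,\mathcal A])u$, and
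$$[L,\mathcal A]u=-\sum_{b=(x,x')}c_b\nabla_b\phi\;\sigma_b(\mathsf K_x-\mathsf K_{x'})u-\sum_b\sum_{y\notin b}\phi(y)\,\eta_y\,\mathsf d_yc_b\,(\nabla_bu)^{\eta_y=0}.$$
By Steps 1 and 2, the first sum contributes $\nabla\phi\cdot D(\rho\nabla\Phi-\Phi\nabla\rho)$ in the limit. The terms of the second sum are odd. By (1.2), Step 1 and Lemma A.3, they contribute $\phi\,\rho D'\nabla\rho\cdot\nabla\Phi$. Hence
$$\iint\partial_s\phi\,\rho\Phi+\nabla\phi\cdot D(\rho\nabla\Phi-\Phi\nabla\rho)+\phi\,\rho D'\nabla\rho\cdot\nabla\Phi=0.$$
Since $\nabla\cdot(D\nabla\rho)=0$, this is the stated equation. Test functions that do not vanish at the final time give the terminal condition. ∎

*Proof of Proposition 3.4.* We have $Y_{xy}u=\eta_x(1-\eta_y)\big[(\mathsf d_yu)^{\eta_x=0}-\mathsf d_xu\big]$. By Proposition 2.3(c) and Lemma 2.2(b), on average over $t'\in t+[\varepsilon^2,2\varepsilon^2]N^2$,
$$E_{q_{t'}}Y_ku=\sum_{x,y}k(x,y)\,\rho(x)(1-\rho(y))\big(\Phi^N(y)-\Phi^N(x)\big)+o(\mathsf l/N),$$
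where $\Phi^N=0$ at ghosts. The kernels $Nk/\mathsf l$ form a precompact family of macroscopic test functions. So we may replace $\Phi^N$ by its limit $\Phi$, which is smooth at these times.

The kernel is now antisymmetric, has mass $O(\mathsf l/(\varepsilon N))$, and is concentrated within distance $O(\varepsilon N)$ of $z$. We may therefore freeze $\rho$ at $z$. Since $\|\phi^2_s-\phi^1_s\|_1\le C\mathsf l/\sqrt{s-t}$, the heat equation also shows that $\langle\phi^2-\phi^1,\Phi\rangle$ changes by $O(\varepsilon\|\Phi\|_{C^2}\mathsf l/N)$. With Lemma 6.3, this gives
$$E_qY_{zz'}u_t=\chi(\rho(z))\big(\Phi(0,z')-\Phi(0,z)\big)+O\big(\varepsilon(1+\|\Phi\|_{C^2})\,\mathsf l/N\big)+o(\mathsf l/N).\tag{7.1}$$
Here the $C^2$ norm is taken over macroscopic times at most $2\varepsilon^2$.

In case (a), parabolic regularity and the maximum principle give $\|\Phi\|_{C^2}\le Ce^{-cT_0}$. Choose $\varepsilon$ small and then $T_0$ large.

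In case (b), uniqueness shows that $\Phi$ is the normalized $G$. If $T-t\le2\varepsilon^2N^2$, take $t'=T$ in Lemma 6.3 instead. Then $Y_k\langle f,\eta\rangle=\sum k(x,y)\eta_x(1-\eta_y)(f(y)-f(x))$, and Lemma 2.2(b) gives (7.1) directly. Let $\varepsilon\to0$. ∎

## Appendix A. Auxiliary Estimates

### A.1 Static inequalities

Let $\mathcal T$ permute the spins within cells of side about $a$ that tile a box $B$ of side $\ell$. The spectral gap and logarithmic Sobolev inequalities for stirring [KL, LY] give
$$\|f-\mathcal Tf\|^2\le Ca^2\sum_{b\text{ in cells}}\|\nabla_bf\|^2,\qquad H(q|\mathcal Tq)\le Ca^2\mathcal D_B,\qquad\|\sqrt q-\sqrt{\mathcal T_Bq}\|^2\le C\ell^2\mathcal D_B.\tag{A.1}$$
Along a coordinate path from $x$ to $y$,
$$\|\nabla_{xy}f\|^2\le C|x-y|\sum_{b\in\text{path}}\|\nabla_bf\|^2.\tag{A.2}$$
We also have the two-scale bound
$$h_B(q)\le Ca^2\mathcal D_B+C\ell^d\Big(a^{-d}\log N+\frac aN+\max_\varphi E_q\langle\varphi,\eta-\rho\rangle^2\Big),\tag{A.3}$$
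where $\varphi$ ranges over probability bumps of scale $a$ in the cells.

To prove (A.3), write $h_B=H(q|\mathcal Tq)+E_q\log(\mathcal Tq/(\bar q\otimes\nu|_B))$. By Stirling's formula, a cell of density $\bar\eta$ contributes at most $C\log N+Ca^d((\bar\eta-\rho)^2+a/N)$ to the logarithm. By the entropy inequality, the quantities $a^dE_q(\bar\eta-\langle\varphi,\eta\rangle)^2$ sum over cells to at most $C(\ell/a)^d+Ca^2\mathcal D_B$.

**Lemma A.1 (hopping).** *Let $\eta_x=1$ and $\eta_y=0$. Place $J=O(1+|x-y|/R)$ boxes of side $cR$ along a coordinate path from $x$ to $y$. Choose a uniform hole $x_j$ in the $j$-th box, and put $x_0=x$ and $x_{J+1}=y$. Then*
$$(\nabla_{xy}f)^2\le(J+1)\sum_{j=0}^J\sigma_{xx_j}(\nabla_{x_jx_{j+1}}f)^2.\tag{A.4}$$
*Under a regular measure, w.o.p. each site is chosen with probability $O(R^{-d})$.*

*Proof.* Move the particle from hole to hole and apply Cauchy–Schwarz. The last claim is Lemma 2.2(b). ∎

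### A.2 Correctors

Let $\mathsf f^\infty_b\in L^2(E_\varrho;\mathbb R^d)$ be the limit of the gradients along a minimizing sequence in (1.1). For a cube $Q$ of side $n$, let $Q^*=\{(x,x+e_i):x\in Q,\ i\le d\}$.

We quote [FGW, Theorem 1.5 and Lemma 4.4] and [GY, Proposition 4.3(4)]; the last two statements are also collected in [GZ]. There is $\alpha>0$ with the following property. For each $\varrho$ there is an $\mathbb R^d$-valued function $\phi$ of the interior spins of $Q$, with $|\phi|\le Cn^{d+2}\log n$, such that $\mathsf h_b=\pi_be_b+\nabla_b\phi$ satisfies
$$\frac1{|Q|}\sum_{b\in Q^*}E_\varrho c_b(p\cdot\mathsf h_b)^2\le(2\chi D+Cn^{-2\alpha})|p|^2,$$
$$\Big|\sum_{b\in Q^*}E_\varrho(c_b\mathsf h_b-D\pi_be_b)\nabla_bf\Big|\le Cn^{-\alpha}|Q|^{1/2}\Big(\sum_{b\in Q^*}E_\varrho(\nabla_bf)^2\Big)^{1/2}\quad\text{for all }f.$$
The constants do not depend on $\varrho$. We decrease $\alpha$ below as needed.

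**Lemma A.2.** *For large $m$ there are a cube $Q$ and $\mathbb R^d$-valued functions $\psi^\varrho,\mathsf v$ of range at most $m$ with the following properties.*

- *They are bounded by $m^C$, as are the first two $\varrho$-derivatives of $\psi^\varrho$.*
- *$\psi^\varrho$ is a sum of odd functions of size $m^C$, and $\sum_{b\in Q^*}c_b\nabla_b\mathsf v=\sum_{b\in Q^*}\pi_be_b$.*
- *The fields $\mathsf f_b=\pi_be_b+\sum_x\nabla_b\tau_x\psi^\varrho$ and $\mathsf a_b=|Q|^{-1}\sum_{x:\,b\in Q^*+x}\nabla_b\tau_x\mathsf v$ satisfy*
$$E_\varrho|\mathsf f_b-D\mathsf a_b|^2+E_\varrho|\mathsf f_b-\mathsf f_b^\infty|^2\le Cm^{-2\alpha}.\tag{A.5}$$

*Proof.* Let $n$ be a small power of $m$. The equation for $\mathsf v$ is a Poisson equation for a finite chain that is reversible for the uniform measure, and its right side has mean zero. The chain has spectral gap at least $cn^{-2}$ and at most $2^{Cn^d}$ states. So there is a solution of size $n^C$.

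Put $\psi=\phi/|Q|$. In the second quoted bound, take for $f$ the components of $\sum_xx\eta_x+\phi-D\mathsf v$. By the equation for $\mathsf v$, this gives $|Q|^{-1}\sum_bE_\varrho|\mathsf h_b-D\nabla_b\mathsf v|^2\le Cn^{-2\alpha}$. Jensen's inequality bounds the first term of (A.5). The first quoted bound, Jensen's inequality and Pythagoras' theorem bound the second.

Subtract from $\psi$ its canonical mean in a box of side $m/2$. This changes $\mathsf f_b$ by $O(n^C/m)$. Solving a Poisson equation for stirring then writes $\psi$ as $\sum_b\nabla_b\psi'$, which is a sum of odd functions. Finally, interpolate smoothly in $\varrho$ from a grid of mesh $m^{-C}$. ∎

Let $V$ be a vector field with $|V|\le1$ that is smooth on scale $\ell$. Put $\Psi_V=\sum_xV(x)\cdot\tau_x\psi^{\rho(x)}$, summing over sites at distance at least $2m$ from the faces. The equation for $\mathsf v$ gives
$$\sum_bV_b\,(c_b-D(\rho))\pi_b+L\Psi_V=\sum_bg_b,\qquad g_b=c_bV\cdot(\mathsf f_b-D\mathsf a_b)+O(m^C/\ell),\tag{A.6}$$
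where each $g_b$ is odd. In a layer of width $O(m)$ along the faces we only have $|g_b|\le m^C$. This layer adds $m^C/\ell$ to the mean square of $g$.

### A.3 Closed forms and the derivative of $D$

We quote the closed-form theorem [FUY, Section 4]. Let $0<\varrho<1$. Suppose a shift-covariant family $\xi_b\in L^2(E_\varrho)$ sums to zero along every closed loop of swaps. Then it is an $L^2$ limit of families of the form $p\cdot e_b\pi_b+\sum_x\nabla_b\tau_x\psi$, with $\psi$ local. As in Lemma A.2, we may take $\psi$ to have zero canonical means.

**Lemma A.3.** *For $p,p'\in\mathbb R^d$,*
$$\sum_i\sum_{y\notin b_i}E_\varrho\Big[\mathsf d_yc_i\,(p\cdot\mathsf f_{b_i}^\infty)^{\eta_y=1}\,(p'\cdot\mathsf f_{b_i}^\infty)^{\eta_y=0}\Big]=2\chi D'(\varrho)\,p\cdot p'.$$

*Proof.* Minimize (1.1) over $\psi$ supported in a fixed cube. Let $Z_p=\sum_x(p\cdot x)\eta_x+\sum_x\tau_x\psi$ be the minimizer, and put $a=\partial_{b_i}Z_p$ and $a'=\partial_{b_i}Z_{p'}$. The resulting approximation of $D\,p\cdot p'$ is $\sum_iE_\varrho[c_iaa']$.

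By minimality, we may freeze $\psi$ when differentiating in $\varrho$. With superscripts denoting the value of $\eta_y$, Russo's formula gives the derivative
$$\sum_i\sum_{y\notin b_i}E_\varrho\big[\mathsf d_yc_i\,a^1a'^0+c_i^1a^1\,\mathsf d_ya'+c_i^0\,\mathsf d_ya\,a'^0\big].$$

The second term equals $\varrho^{-1}\sum_iE_\varrho[c_i\,a\,\partial_{b_i}(\mathsf KZ_{p'}-Z_{p'})]$, where $\mathsf K=\sum_y\mathsf K_y$. The function $\mathsf KZ_{p'}-Z_{p'}$ is a sum of translates of a function supported in the same cube. So this term vanishes by the Euler–Lagrange equation. The third term vanishes in the same way, with holes in place of particles.

As the cube grows, the first term converges locally uniformly in $\varrho$, by (A.5). Since $E_\varrho\pi_{b_i}^2=2\chi$, the lemma follows. ∎
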